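\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newcommand{\D}{\mathbb{D}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\HK}{\mathcal{K}}
\newcommand{\HP}{\mathcal{P}}
\newcommand{\MD}{M(D(\mu))}
\newcommand{\db}{\overline{\partial}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\re}{\operatorname{Re}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}

\begin{document}
\title{Sharp corona theorem for the Dirichlet-type space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This paper uses unitary symbols of Hankel operators to solve the corona problem, with finitely or countably many data, in the multiplier algebra of every superharmonically weighted Dirichlet space $D(\mu)$: if
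\[
f=(f_j)\ \text{is a contractive column multiplier}\quad\text{and}\quad \inf_{z\in\D}\sum_j|f_j(z)|^2\ge\delta^2>0,
\]
then there is a column multiplier $g=(g_j)$ with
\[
\sum_jf_jg_j=1\quad\text{and}\quad \|g\|_{\MD}\le 150\,\delta^{-2}\log(e/\delta).
\]
The solution does not depend on $\mu$, because its local Dirichlet integral is dominated by that of $f$ at every point of the closed disk. We also construct pairs of polynomials for which every solution has norm at least $\frac1{30}\delta^{-2}\log(e/\delta)$. Hence this is the optimal order for a bound valid for all $\mu$, and it is the exact order of the best constant in Carleson's corona theorem for $H^\infty$.
\end{abstract}
\maketitle

\section{Introduction}\label{s1}

\subsection{The space $D(\mu)$ and its column multipliers}

Let $dA$ and $dm$ be the normalized Lebesgue measures on the unit disk $\D$ and the unit circle $\T$, and let $\|\cdot\|_2$ be the norm of $L^2(dm)$. For $h$ in the Hardy space $H^2$ and $\lambda\in\overline{\D}$ put
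\[
L_\lambda h=\frac{h-h(\lambda)}{z-\lambda}\quad\text{and}\quad D_\lambda(h)=\int_\T|L_\lambda h|^2\,dm .
\]
For $\lambda\in\T$ the value $h(\lambda)$ is a nontangential limit, and $D_\lambda(h)=\infty$ when this limit does not exist. The number $D_\lambda(h)$ is the local Dirichlet integral of $h$.

A finite positive Borel measure $\mu$ on $\overline\D$ determines the superharmonic weight
\[
U_\mu(z)=\int_\D\log\left|\frac{1-\overline wz}{z-w}\right|^2\frac{d\mu(w)}{1-|w|^2}+\int_\T\frac{1-|z|^2}{|w-z|^2}\,d\mu(w).
\]
The Dirichlet-type space $D(\mu)$ of Richter \cite{Ri91} and Aleman \cite{Al93} consists of the $h\in H^2$ for which
\begin{equation}\label{norm}
\|h\|_{D(\mu)}^2=\|h\|_2^2+\int_\D|h'|^2U_\mu\,dA=\|h\|_2^2+\int_{\overline\D}D_\lambda(h)\,d\mu(\lambda)
\end{equation}
is finite. The second equality is from \cite{RS91} and \cite[Theorem IV.1.9]{Al93}, and only the last expression will be used. The choice $\mu=0$ gives $H^2$, and $\mu=m$ gives the Dirichlet space $\mathcal D$. The spaces $\mathcal D_\alpha$ with weights $(1-|z|^2)^{1-\alpha}$, $0<\alpha<1$, also belong to this family.

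Let $1\le n\le\infty$. For $x,y\in\ell^2_n$ we write $|x|$ for the norm and $x\cdot y=\sum_jx_jy_j$. For a sequence $f=(f_j)_{j=1}^n$ of functions in $H^2$ set
\[
\|f\|_\infty=\sup_{z\in\D}|f(z)|,\qquad D_\lambda(f)=\sum_jD_\lambda(f_j),\qquad \|f\|^2_{D(\mu)}=\sum_j\|f_j\|_{D(\mu)}^2 .
\]
We call $f$ a column multiplier if
\[
\|f\|_{\MD}=\sup\big\{\|fh\|_{D(\mu)}:\ h\in D(\mu),\ \|h\|_{D(\mu)}\le1\big\}<\infty .
\]
For finite $n$ this just means that each $f_j$ lies in the multiplier algebra $\MD$. Testing on reproducing kernels gives $\|f\|_\infty\le\|f\|_{\MD}$, with equality when $\mu=0$.

\subsection{Quantitative corona principle for $\MD$}

Luo \cite{Lu22} proved the corona theorem for finitely many functions in $\MD$. For data with $\|f_j\|_{\MD}\le1$ and $|f|\ge\delta$, his proof bounds the solutions by a multiple of $n^3\delta^{-4}$. The case $n=\infty$ was left there for later study. Put
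\[
\Lambda(\delta)=\frac1{\delta^2}\log\frac e\delta,\qquad 0<\delta\le1 .
\]
Our main result is the following.

\begin{theorem}\label{t1}
Let $\mu$ be a finite positive Borel measure on $\overline\D$ and let $1\le n\le\infty$. If $f=(f_j)_{j=1}^n$ satisfies
\begin{equation}\label{data}
\|f\|_{\MD}\le1\quad\text{and}\quad |f(z)|\ge\delta>0\quad\forall\ z\in\D,
\end{equation}
then there is $g=(g_j)_{j=1}^n$ such that
\[
f\cdot g=1\quad\text{and}\quad\|g\|_{\MD}\le150\,\Lambda(\delta).
\]
\end{theorem}

It is a consequence of a pointwise statement in which no measure appears.

\begin{theorem}\label{t2}
Let $1\le n\le\infty$, and let $f:\D\to\ell_n^2$ be holomorphic with $0<\delta\le|f|\le1$. Then there is a holomorphic $g:\D\to\ell^2_n$ such that $f\cdot g=1$, $\|g\|_\infty\le50\,\Lambda(\delta)$, and
\[
D_\lambda(g)^{1/2}\le50\,\Lambda(\delta)\,D_\lambda(f)^{1/2}\quad\forall\ \lambda\in\overline\D .
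\]
\end{theorem}

Let $C_{\mu,n}(\delta)$ be the best constant in Theorem \ref{t1}, that is, the supremum of $\inf\{\|g\|_{\MD}:f\cdot g=1\}$ over all $f$ obeying \eqref{data}.

\begin{theorem}\label{t3}
Let $0<\delta\le1$ and $2\le n\le\infty$.
\begin{itemize}
\item[\rm(i)] There is a pair of polynomials $f=(f_1,f_2)$ with $\delta\le|f|\le1$ on $\D$ such that every solution $g\in H^2\times H^2$ of $f\cdot g=1$ has $\|g\|_2\ge\Lambda(\delta)/30$.
\item[\rm(ii)] If $\supp\mu$ omits a point of $\T$, in particular if $\mu=0$, then
\[
\tfrac1{30}\,\Lambda(\delta)\le C_{\mu,n}(\delta)\le150\,\Lambda(\delta).
\]
\item[\rm(iii)] For every $\mu$ and $\varepsilon>0$ there is $c(\mu,\varepsilon)>0$ such that $C_{\mu,n}(\delta)\ge c(\mu,\varepsilon)\,\delta^{-2+\varepsilon}$.
\end{itemize}
\end{theorem}

These theorems relate to earlier work as follows.

\begin{itemize}
\item[$\rhd$] For general $\mu$, Theorem \ref{t1} extends \cite{Lu22} to countably many functions, with a constant independent of $n$ and $\mu$. In the normalization of \cite{Lu22}, applying it to $f/\sqrt n$ replaces $n^3\delta^{-4}$ by $150\sqrt n\,\delta^{-2}\log(e\sqrt n/\delta)$.

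\item[$\rhd$] For $D(\mu)=H^2$ the corona theorem is Carleson's \cite{Ca62}. Countably many functions were treated by Rosenblum \cite{Ro80}, Tolokonnikov \cite{To81} and Uchiyama \cite{Uc80}, and the upper bound of order $\Lambda(\delta)$ is Uchiyama's (see \cite[Appendix 3]{Nik86}). Tolokonnikov \cite{To81} gave a lower bound of order $\delta^{-2}$, which Treil \cite{Tre02} raised to $\delta^{-2}\log\log(1/\delta)$. To our knowledge this was the best lower bound available; see the discussions in \cite{Tre07,CX22}. Theorem \ref{t3} closes the gap.

\item[$\rhd$] For $\mathcal D$ and $\mathcal D_\alpha$, the finite case is due to Tolokonnikov \cite{To91} and Xiao \cite{Xi98}. The countable case, under the same column hypothesis as ours, is due to Trent \cite{Tr04} and Kidane--Trent \cite{KT13}. The bound in \cite{Tr04} has order $\delta^{-3}$. Theorems \ref{t1} and \ref{t3}(iii) show that the correct exponent is $2$. For an individual measure whose support contains $\T$, such as $\mu=m$, we do not decide whether the logarithm is needed.

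\item[$\rhd$] Integrating the estimate of Theorem \ref{t2} against $\mu$ gives the corona theorem for the algebra $H^\infty\cap D(\mu)$ as well, for every $\mu$. This was known for $\mu=m$ by Nicolau \cite{Ni90}, and for finite sums of point masses on $\T$ by Luo \cite{Lu14}.
\end{itemize}

The argument in \cite{Lu22} rests on the Cauchy dual of $D(\mu)$, on Shimorin's theorem \cite{Sh02} that $D(\mu)$ is a complete Nevanlinna--Pick space, and on the Toeplitz corona theorem. None of these is needed here. We follow the Wolff--Uchiyama proof for $H^\infty$, but we choose a particular bounded solution of the $\db$-equation, namely a column of a unitary symbol of the associated Hankel operator. Such symbols come from the theory of Adamyan, Arov and Krein \cite{AAK68}; see \cite{DG83} for matrices. The idea that their analytic part is as regular as their antianalytic part goes back to Peller and Khrushchev \cite{PK82}; see also \cite{Pe03}. Related treatments of the corona problem in algebras of smooth functions are in \cite{To91,Nik17}. The form of this idea that we need is a pointwise one, and it is proved in \S\ref{s2}. Theorems \ref{t1} and \ref{t2} are proved in \S\ref{s3}. In \S\ref{s4} we prove Theorem \ref{t3} by constructing an analytic martingale and transferring it to the disk by the method of Poletsky \cite{Po91} and Bu--Schachermayer \cite{BS92}.

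Throughout, $\Delta=\partial\db$. For a Hilbert space $E$, the orthogonal projections of $L^2(E)$ onto $H^2(E)$ and its orthogonal complement are denoted by $P_+$ and $P_-$.

\section{Local Dirichlet integral and unitary symbol}\label{s2}

\subsection{Local Dirichlet integral}

We first show that domination of local Dirichlet integrals inside the disk passes to the boundary and then to multiplier norms.

\begin{lemma}\label{bdry}
Let $f,g\in H^\infty(\ell^2_n)$ and $C>0$. If $D_\lambda(g)\le C^2D_\lambda(f)$ for all $\lambda\in\D$, then the same holds for all $\lambda\in\T$.
\end{lemma}

\begin{proof}
By Fatou's lemma for series, it suffices to check the following known inequalities (cf. \cite{RS91}) for scalar $h\in H^\infty$, $\zeta\in\T$ and $0<r<1$:
\[
rD_{r\zeta}(h)\le D_\zeta(h)\le\liminf_{t\to1}D_{t\zeta}(h).
\]
The integral $\int_\T|h-c|^2|z-r\zeta|^{-2}dm$ is smallest for $c=h(r\zeta)$, and $|z-r\zeta|^2\ge r|z-\zeta|^2$ on $\T$. This gives the first inequality.

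For the second, suppose the lower limit is finite, and choose $t_k\to1$ realizing it such that $h(t_k\zeta)$ converges to some $c$. The functions $L_{t_k\zeta}h$ are bounded in $H^2$ and converge pointwise in $\D$ to $q=(h-c)/(z-\zeta)$. So $q\in H^2$ and $\|q\|_2^2$ is at most the lower limit. Since
\[
|h(z)-c|\le\|q\|_2\,|z-\zeta|\,(1-|z|^2)^{-1/2},
\]
the nontangential limit of $h$ at $\zeta$ is $c$. Thus $D_\zeta(h)=\|q\|_2^2$.
\end{proof}

\begin{lemma}\label{mult}
Let $f,g\in H^\infty(\ell_n^2)$.
\begin{itemize}
\item[\rm(i)] If $\|f\|_{\MD}\le1$, $\|g\|_\infty\le C$ and $D_\lambda(g)\le C^2D_\lambda(f)$ for all $\lambda\in\overline\D$, then $\|g\|_{\MD}\le3C$.
\item[\rm(ii)] $\displaystyle\|f\|_{\MD}\le\|f\|_\infty+\big(1+\mu(\overline\D)\big)^{1/2}\sup_{\lambda\in\supp\mu}D_\lambda(f)^{1/2}$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $h\in D(\mu)$. Whenever $D_\lambda(h)$ and $D_\lambda(f)$ are finite, the identity $L_\lambda(f_jh)=f_jL_\lambda h+h(\lambda)L_\lambda f_j$ yields
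\begin{equation}\label{prod}
\Big|D_\lambda(fh)^{1/2}-|h(\lambda)|D_\lambda(f)^{1/2}\Big|\le\|f\|_\infty D_\lambda(h)^{1/2}.
\end{equation}

(i) Since $1\in D(\mu)$, the numbers $D_\lambda(h)$, $D_\lambda(f)$ and $D_\lambda(g)$ are finite for $\mu$-a.e. $\lambda$. Using \eqref{prod} first for $g$ and then for $f$, we get
\begin{align*}
D_\lambda(gh)^{1/2}&\le CD_\lambda(h)^{1/2}+C|h(\lambda)|D_\lambda(f)^{1/2}\\
&\le2CD_\lambda(h)^{1/2}+CD_\lambda(fh)^{1/2}.
\end{align*}
Also $\|gh\|_2\le C\|h\|_2$. By \eqref{norm} and Minkowski's inequality,
\[
\|gh\|_{D(\mu)}\le2C\|h\|_{D(\mu)}+C\|fh\|_{D(\mu)}\le3C\|h\|_{D(\mu)}.
\]

(ii) We have $h(\lambda)=h(0)+\lambda(L_\lambda h)(0)$, so $|h(\lambda)|\le\|h\|_2+D_\lambda(h)^{1/2}$. Hence $\|h\|_{L^2(\mu)}\le(1+\mu(\overline\D))^{1/2}\|h\|_{D(\mu)}$. Now apply \eqref{prod} and Minkowski's inequality.
\end{proof}

\subsection{Unitary symbol}

For $\lambda\in\D$ let
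\[
dm_\lambda=\frac{1-|\lambda|^2}{|z-\lambda|^2}\,dm\quad\text{and}\quad\tau_\lambda(z)=\frac{\lambda-z}{1-\overline\lambda z}.
\]
For a Hilbert space $E$ and $v\in L^2(E)$ define
\[
\sigma_\lambda(v)=\min_{c\in E}\|v-c\|_{L^2(m_\lambda)},\qquad
\rho_\lambda(v)=\min_{h\in H^2(E)}\|v-h\|_{L^2(m_\lambda)} .
\]
Then $\rho_0(v)=\|P_-v\|_2$, and a change of variables gives
\begin{equation}\label{mob}
\sigma_\lambda(v)=\sigma_0(v\circ\tau_\lambda),\qquad\rho_\lambda(v)=\rho_0(v\circ\tau_\lambda).
\end{equation}
Moreover,
\begin{equation}\label{garsia}
\sigma_\lambda(f)^2=(1-|\lambda|^2)D_\lambda(f)\quad\forall\ f\in H^2(\ell^2_n).
\end{equation}

For a bounded $d\times d$ matrix function $\Phi$ on $\T$, let $H_\Phi p=P_-(\Phi p)$ and $T_\Phi p=P_+(\Phi p)$, $p\in H^2(\C^d)$. The map $p\mapsto(1-|\lambda|^2)^{1/2}(1-\overline\lambda z)^{-1}p\circ\tau_\lambda$ is a unitary involution of $L^2(\C^d)$ preserving $H^2(\C^d)$. Therefore
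\begin{equation}\label{hmob}
\|H_{\Phi\circ\tau_\lambda}\|=\|H_\Phi\|.
\end{equation}

The next lemma is known (\cite{AAK68,DG83,Pe03}). We include a proof by the extension method of Adamyan, Arov and Krein.

\begin{lemma}\label{aak}
If $\|H_\Phi\|\le\frac12$, then there is a unitary-valued $d\times d$ matrix function $V$ on $\T$ such that $V-\Phi$ has entries in $H^\infty$ and $\|H_{V^*}\|\le\frac12$.
\end{lemma}

\begin{proof}
Write $X_\pm=P_\pm L^2(\C^d)$ and $x_\pm=P_\pm x$. Let $\HK$ be $L^2(\C^d)$ with the new inner product
\[
[x,y]=\langle x,y\rangle+\langle H_\Phi x_+,y_-\rangle+\langle x_-,H_\Phi y_+\rangle .
\]
Then $\frac12\|x\|_2^2\le\|x\|_\HK^2\le\frac32\|x\|_2^2$. The two inner products agree on $X_+$ and on $X_-$, and $[p,q]=\langle\Phi p,q\rangle$ for $p\in X_+$, $q\in X_-$. It follows that multiplication by $z$ is a $\HK$-isometry of $X_++\overline zX_-$ onto $zX_++X_-$. Both subspaces are closed of codimension $d$, so this isometry extends to a unitary operator $W$ on $\HK$. The formulas
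\[
j_+(\overline z^kp)=W^{-k}p,\qquad j_-(z^kq)=W^kq\qquad(p\in X_+,\ q\in X_-,\ k\ge0)
\]
define isometries $j_\pm:L^2(\C^d)\to\HK$. They satisfy $j_\pm(zx)=Wj_\pm x$, and hence $j_\pm^*Wy=zj_\pm^*y$.

We claim that both are onto. For $y\in\HK$ we have
\[
\|y\|_\HK^2=\langle j_+^*y,y_+\rangle+\langle j_-^*y,y_-\rangle,
\]
and so $\|y\|_\HK\le\sqrt2\,(\|P_+j_+^*y\|_2+\|P_-j_-^*y\|_2)$. If $j_-^*x=0$, the choice $y=W^{-k}x$ gives
\[
\|x\|_\HK\le\sqrt2\,\|P_+(\overline z^kj_+^*x)\|_2\to0\quad\text{as }k\to\infty .
\]
If $j_+^*x=0$, the choice $y=W^kx$ gives $x=0$ in the same way. This proves the claim.

Thus $j_-^*j_+$ is a unitary operator on $L^2(\C^d)$ commuting with $z$, so it is multiplication by a unitary-valued function $V$. For $p\in X_+$ and $q\in X_-$ we have $\langle Vp,q\rangle=[p,q]=\langle\Phi p,q\rangle$. Hence $H_V=H_\Phi$, and $V-\Phi$ is analytic.

Applying $j_-^*$ to $\HK=X_++X_-$ gives $L^2(\C^d)=VX_++X_-$, so $T_V$ is onto. Also
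\[
\|T_Vp\|_2^2=\|p\|_2^2-\|H_\Phi p\|_2^2\ge\tfrac34\|p\|_2^2 .
\]
So $T_V$ is invertible, and its adjoint $T_{V^*}$ obeys the same lower bound. As $V^*$ is unitary-valued, this says that $\|H_{V^*}\|\le\frac12$.
\end{proof}

\begin{prop}\label{symbol}
Let $E$ be a finite-dimensional Hilbert space, $\Psi\in L^\infty(E)$ and $K>0$. Suppose that $\|P_-(h\Psi)\|_2\le K\|h\|_2$ for all scalar $h\in H^2$. Then there is $a\in\Psi+H^\infty(E)$ such that
\[
|a|\le2K\ \text{a.e. on }\T\quad\text{and}\quad\sigma_\lambda(a)\le2\rho_\lambda(\Psi)\quad\forall\ \lambda\in\D .
\]
\end{prop}

\begin{proof}
Identify $E$ with $\C^d$. Let $\Phi$ be the matrix function whose first column is $\Psi/(2K)$ and whose other columns vanish, and take $V$ from Lemma \ref{aak}. Using the Hilbert--Schmidt norm on matrices, we show that
\begin{equation}\label{osc}
\sigma_\lambda(V)\le2\rho_\lambda(V).
\end{equation}
We use only that $V$ is unitary-valued with $\|H_V\|\le\frac12$ and $\|H_{V^*}\|\le\frac12$. So by \eqref{mob} and \eqref{hmob} we may take $\lambda=0$.

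Split $V=V_-+V_0+V_+$ into its negative, zero and positive frequencies, and let $P_>$ be the projection onto positive frequencies. Applying $P_>$ to $V^*V=I$ gives
\[
P_>(V^*V_+)=-(V_-)^*V_0-P_>(V^*V_-).
\]
The left side equals $zT_{V^*}(\overline zV_+)$, column by column, so its norm is at least $\frac{\sqrt3}2\|V_+\|_2$. The matrix $V_0$ is a contraction, and $q\mapsto P_+(V^*q)$ is the adjoint of $H_V$. So the norm of the right side is at most $\frac32\|V_-\|_2$. Hence $\|V_+\|_2^2\le3\|V_-\|_2^2$, and
\[
\sigma_0(V)^2=\|V_-\|_2^2+\|V_+\|_2^2\le4\|V_-\|_2^2=4\rho_0(V)^2 .
\]
This proves \eqref{osc}.

Let $a$ be the first column of $2KV$. Then $|a|=2K$, $a-\Psi\in H^\infty(E)$, and
\[
\sigma_\lambda(a)\le2K\sigma_\lambda(V)\le4K\rho_\lambda(V)=4K\rho_\lambda(\Phi)=2\rho_\lambda(\Psi).\qedhere
\]
\end{proof}

\section{Quantitative corona principle}\label{s3}

Assume for now that $2\le n<\infty$ and that $f$ is holomorphic near $\overline\D$, with $\delta\le|f|\le1$ on $\overline\D$. Let $E$ be the space of antisymmetric $n\times n$ matrices, with
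\[
|a|^2=\sum_{j<k}|a_{jk}|^2\quad\text{and}\quad a\cdot b=\sum_{j<k}a_{jk}b_{jk}.
\]
For $x,y\in\C^n$ let $x\wedge y=(x_jy_k-x_ky_j)_{j,k}\in E$. Then $|x\wedge y|^2=|x|^2|y|^2-|\langle x,y\rangle|^2$ and $y\cdot(ax)=a\cdot(y\wedge x)$. Consequently
\begin{equation}\label{alg}
|ax|\le|a||x|\quad\text{and}\quad x\cdot(ax)=0\quad\forall\ (a,x)\in E\times\C^n .
\end{equation}
Put
\[
\phi=\frac{\overline f}{|f|^2},\qquad\omega=\db\phi\wedge\phi=\frac{\overline{f'\wedge f}}{|f|^4},\qquad u=\log\frac{|f|^2}{\delta^2},\qquad B=6\log\frac e\delta .
\]
Since $f\cdot\phi=1$, $f\cdot\db\phi=0$ and $\Delta u=|f'\wedge f|^2/|f|^4$, we have
\begin{equation}\label{omega}
\omega f=\db\phi,\qquad|\omega|=\delta^{-2}e^{-u}(\Delta u)^{1/2},\qquad\partial\omega=-2\,\omega\,\partial u .
\end{equation}
Let $\Psi$ be any smooth $E$-valued solution of $\db\Psi=\omega$ near $\overline\D$, for instance the Cauchy transform of a cut-off of $\omega$.

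Part (i) of the next lemma is the Wolff--Uchiyama estimate. Part (ii) bounds $\rho_\lambda(\Psi)$ with a loss of $|f(\lambda)|^{-1}$, which will be recovered when the symbol is multiplied by $f$.

\begin{lemma}\label{wolff}
We have:
\begin{itemize}
\item[\rm(i)] $\|P_-(h\Psi)\|_2\le3B\delta^{-2}\|h\|_2$ for all $h\in H^2$;
\item[\rm(ii)] $|f(\lambda)|\,\rho_\lambda(\Psi)\le B\delta^{-2}\sigma_\lambda(f)$ for all $\lambda\in\D$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $d\nu=2\log(1/|z|)\,dA$. Green's formula reads
\begin{equation}\label{green}
\int_\T v\,dm-v(0)=\int_\D\Delta v\,d\nu\quad\forall\ v\in C^2(\overline\D).
\end{equation}
Let $p$ be a scalar or $E$-valued polynomial. By \eqref{green}, $\int_\D|p'|^2d\nu\le\|p\|_2^2$. If $v\in C^2(\overline\D)$ is subharmonic with $0\le v\le B/3$, and $\psi=3v/B$, then
\[
\Delta(e^\psi|p|^2)=e^\psi\big(|p|^2\Delta\psi+|p'+p\,\partial\psi|^2\big)\ge|p|^2\Delta\psi .
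\]
So \eqref{green} gives $\int_\D|p|^2\Delta v\,d\nu\le\frac e3B\|p\|_2^2$. We apply this to $v=u$ and to $v=u-1+e^{-u}$. Both take values in $[0,B/3]$, and the second has $\Delta v=(1-e^{-u})\Delta u+e^{-u}|\partial u|^2$. Thus
\begin{equation}\label{carl}
\int_\D|p|^2\Delta u\,d\nu\le B\|p\|_2^2,\qquad\int_\D|p|^2e^{-u}|\partial u|^2\,d\nu\le B\|p\|_2^2 .
\end{equation}

Now let $h$ be a scalar polynomial, and let $p$ be an $E$-valued polynomial with $p(0)=0$ and $\|p\|_2\le1$. By \eqref{green} and \eqref{omega},
\[
\int_\T h\,\Psi\cdot p\,dm=\int_\D\Big(h'\,\omega\cdot p+h\,\omega\cdot(p'-2p\,\partial u)\Big)\,d\nu .
\]
The integrand on the right has modulus at most
\[
\delta^{-2}(\Delta u)^{1/2}\Big(|h'||p|+|h||p'|+2|h||p|e^{-u/2}|\partial u|\Big).
\]
Use the Cauchy--Schwarz inequality and \eqref{carl}, and take the supremum over $p$. This gives
\begin{equation}\label{key}
\delta^2\|P_-(h\Psi)\|_2\le\sqrt B\Big(\int_\D|h'|^2d\nu\Big)^{1/2}+(1+2\sqrt B)\Big(\int_\D|h|^2\Delta u\,d\nu\Big)^{1/2}.
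\end{equation}
Note that $1+2\sqrt B\le B$, because $B\ge6$.

(i) By \eqref{carl}, the right side of \eqref{key} is at most $(2\sqrt B+2B)\|h\|_2\le3B\|h\|_2$. Polynomials are dense in $H^2$, so (i) follows.

(ii) By \eqref{green} and the inequality $\log t\le t-1$,
\[
\int_\D\Delta u\,d\nu=\int_\T\log\frac{|f|^2}{|f(0)|^2}\,dm\le\frac{\|f\|_2^2-|f(0)|^2}{|f(0)|^2}=\frac{\sigma_0(f)^2}{|f(0)|^2}.
\]
So \eqref{key} with $h=1$ gives (ii) for $\lambda=0$. For general $\lambda$, note that $\db(\Psi\circ\tau_\lambda)=\overline{\tau_\lambda'}\,(\omega\circ\tau_\lambda)$ is the function $\omega$ formed from $f\circ\tau_\lambda$. Apply the case $\lambda=0$ to $f\circ\tau_\lambda$ and $\Psi\circ\tau_\lambda$, and use \eqref{mob}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
We may assume $n\ge2$, by adding a zero component if necessary. By \eqref{garsia} and Lemma \ref{bdry}, it is enough to find a holomorphic solution $g$ with
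\begin{equation}\label{goal}
\|g\|_\infty\le50\Lambda(\delta)\quad\text{and}\quad\sigma_\lambda(g)\le50\Lambda(\delta)\,\sigma_\lambda(f)\quad\forall\ \lambda\in\D .
\end{equation}

First let $n<\infty$ and let $f$ be holomorphic near $\overline\D$. Lemma \ref{wolff} and Proposition \ref{symbol} provide $b\in H^\infty(E)$ such that $a=\Psi+b$ satisfies
\begin{equation}\label{abound}
|a|\le6B\delta^{-2}\ \text{a.e. on }\T,\qquad|f(\lambda)|\,\sigma_\lambda(a)\le2B\delta^{-2}\sigma_\lambda(f).
\end{equation}
Define $g=\phi-(\Psi+b)f$ on $\D$. This function is bounded, it is holomorphic by \eqref{omega}, and $f\cdot g=1$ by \eqref{alg}. Its boundary values are $\phi-af$, so
\[
\|g\|_\infty\le\delta^{-1}+6B\delta^{-2}\le37\Lambda(\delta).
\]
Fix $\lambda\in\D$ and choose $c\in E$ with $\|a-c\|_{L^2(m_\lambda)}=\sigma_\lambda(a)$. On $\T$ we have
\[
g-\big(\phi(\lambda)-cf(\lambda)\big)=\big(\phi-\phi(\lambda)\big)-a\big(f-f(\lambda)\big)-(a-c)f(\lambda)
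\]
and
\[
|\phi-\phi(\lambda)|=\frac{|f-f(\lambda)|}{|f|\,|f(\lambda)|}\le\delta^{-2}|f-f(\lambda)| .
\]
Taking norms in $L^2(m_\lambda)$ and using \eqref{alg} and \eqref{abound}, we obtain
\[
\sigma_\lambda(g)\le(1+6B+2B)\,\delta^{-2}\sigma_\lambda(f)\le49\Lambda(\delta)\,\sigma_\lambda(f).
\]
So \eqref{goal} holds.

In the general case take $r_k\uparrow1$ and put
\[
f^{(k)}(z)=\big(f_1(r_kz),\dots,f_{n_k}(r_kz)\big).
\]
If $n<\infty$ we take $n_k=n$. If $n=\infty$, Dini's theorem lets us choose finite $n_k\to\infty$ with $|f^{(k)}|\ge r_k\delta$ on $\overline\D$. Let $g^{(k)}$ be the solution just constructed for $f^{(k)}$, with $r_k\delta$ in place of $\delta$. We regard both as $\ell^2_n$-valued by adding zeros.

Then $f^{(k)}\to f$ in $H^2(\ell^2_n)$, and a subsequence of $g^{(k)}$ converges weakly in $H^2(\ell_n^2)$ to some $g$. For each $z\in\D$ we have $f^{(k)}(z)\to f(z)$ in norm and $g^{(k)}(z)\to g(z)$ weakly. Hence $f(z)\cdot g(z)=1$ and $|g(z)|\le50\Lambda(\delta)$. Finally, $\sigma_\lambda$ is a continuous seminorm on $H^2(\ell_n^2)$, so it is weakly lower semicontinuous. This gives the second inequality in \eqref{goal}.
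\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}]
By \eqref{data} we have $\delta\le|f|\le1$. Take $g$ from Theorem \ref{t2} and apply Lemma \ref{mult}(i) with $C=50\Lambda(\delta)$.
\end{proof}

\section{Sharpness}\label{s4}

\subsection{Invariant of the Bezout equation}

For $x\in\C^2$ put $Jx=(x_2,-x_1)$, so that $x\cdot Jx=0$ and $J^2=-I$. Let
\[
Q=\{(x,y)\in\C^2\times\C^2:\ x\cdot y=1\}.
\]
Every $(x,y)\in Q$ satisfies
\[
y=\frac{\overline x}{|x|^2}+t\,Jx,\quad\text{where}\quad t=t(x,y)=\frac{y\cdot\overline{Jx}}{|x|^2}.
\]

\begin{lemma}\label{inv}
Let $(f,g^0)$ be holomorphic near $\overline\D$ with values in $Q$. Then every $g\in H^2\times H^2$ with $f\cdot g=1$ satisfies
\[
\left|\int_\T\zeta\,t\big(f(\zeta),g^0(\zeta)\big)\,dm(\zeta)\right|\le\|g\|_2\left(\int_\T\frac{dm}{|f|^2}\right)^{1/2}.
\]
\end{lemma}

\begin{proof}
We have $g-g^0=b\,Jf$ with $b=g_1g_2^0-g_2g_1^0\in H^2$. So $t(f,g)=t(f,g^0)+b$, and the integral on the left does not change when $g^0$ is replaced by $g$. Now use $|t(f,g)|\le|g|/|f|$.
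\end{proof}

We shall make the left side large while keeping $|f|$ close to $1$ on most of $\T$. To do this we run a random walk on $Q$ in which $\log|x|$ drifts upward only where $|x|$ is comparable to $\delta$. Each unit of this drift adds at least a fixed multiple of $\delta^{-2}$ to the mean of $\zeta t$, and the total drift needed to reach $|x|=1$ is about $\log(1/\delta)$.

\subsection{Analytic martingale}

Until the proof of Theorem \ref{t3} we assume $\delta\le e^{-2}$. Put
\[
s(x)=\log\frac{|x|}\delta,\qquad s_*=\log\frac1\delta\ge2,
\]
and
\[
S=\big\{(\zeta,x,y)\in\T\times Q:\ \tfrac14<s(x)<s_*\big\}.
\]
For $\frac14<s<s_*$ define the continuous functions
\begin{gather*}
\alpha(s)=\tfrac14\min\{1,s_*-s\},\qquad\beta(s)=\min\big\{1,\max\{0,2-2s\}\big\},\\
\gamma(s)=\tfrac12\log\big(1+\beta(s)^2\big).
\end{gather*}
Given $(\zeta,x,y)\in S$, evaluate $\alpha,\beta,\gamma$ at $s=s(x)$, and for $w\in\C$ set
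\begin{equation}\label{step}
x_w=e^{\alpha w}\big(x+\beta\zeta w\,J\overline x\big),\qquad y_w=e^{-\alpha w}\frac{\overline x}{|x|^2}+t(x,y)\,Jx_w .
\end{equation}
The map $w\mapsto(x_w,y_w)$ is entire, takes values in $Q$, and equals $(x,y)$ at $w=0$.

\begin{lemma}\label{onestep}
For $(\zeta,x,y)\in S$ we have:
\begin{itemize}
\item[\rm(i)] $0<s(x_w)<s_*$ for $|w|\le1$;
\item[\rm(ii)] $s(x_w)=s+\alpha\re w+\gamma$ and $(\zeta,x_w,y_w)\in S$ for $|w|=1$;
\item[\rm(iii)] $\displaystyle\re\int_\T\zeta\,t(x_w,y_w)\,dm(w)\ge\re\big(\zeta\,t(x,y)\big)+\frac{\gamma}{2e^2\delta^2}$.
\end{itemize}
\end{lemma}

\begin{proof}
The vectors $x$ and $J\overline x$ are orthogonal and have the same length. Hence
\begin{equation}\label{modulus}
|x_w|^2=|x|^2e^{2\alpha\re w}(1+\beta^2|w|^2).
\end{equation}

(i) We have $s(x_w)\ge s-\frac14>0$. If $s<1$, then $s(x_w)<\frac54+\frac12\log2<2\le s_*$. If $s\ge1$, then $\beta=0$ and $s(x_w)\le s+\frac14(s_*-s)<s_*$.

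(ii) The formula follows from \eqref{modulus}. If $s>\frac12$, then $s(x_w)>\frac14$. If $s\le\frac12$, then $\gamma=\frac12\log2>\alpha$, so $s(x_w)>s>\frac14$.

(iii) From $x\cdot Jx_w=-\beta\zeta we^{\alpha w}|x|^2$ and \eqref{modulus} we get, for $|w|=1$,
\[
t(x_w,y_w)-t(x,y)=\frac{e^{-\alpha w}\,\overline{x\cdot Jx_w}}{|x|^2|x_w|^2}=-\frac{\beta\,\overline\zeta\,\overline w\,e^{-2\alpha w}}{|x|^2(1+\beta^2)}.
\]
The mean of $\overline we^{-2\alpha w}$ over $\T$ is $-2\alpha$. Therefore
\[
\int_\T\zeta\,t(x_w,y_w)\,dm(w)=\zeta\,t(x,y)+\frac{2\alpha\beta}{|x|^2(1+\beta^2)}.
\]
If $\beta=0$, then $\gamma=0$ and we are done. Otherwise $s<1$, so $\alpha=\frac14$ and $|x|\le e\delta$. The last fraction is then at least $\beta/(4e^2\delta^2)$, and $\beta\ge2\gamma$.
\end{proof}

Let $\zeta,w_1,w_2,\dots$ be independent random variables, uniformly distributed on $\T$. Start from
\[
x^0=(e^{1/2}\delta,0),\qquad y^0=(e^{-1/2}\delta^{-1},0),
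\]
and obtain $(x^{k+1},y^{k+1})$ from $(\zeta,x^k,y^k)$ by \eqref{step} with $w=w_{k+1}$. By Lemma \ref{onestep}(ii), $(\zeta,x^k,y^k)\in S$ for all $k$.

\begin{lemma}\label{walk}
We have
\[
\lim_{k\to\infty}\EE\,|x^k|^{-2}=1\quad\text{and}\quad\liminf_{k\to\infty}\re\EE\big[\zeta\,t(x^k,y^k)\big]\ge\frac{\Lambda(\delta)}{4e^2}.
\]
\end{lemma}

\begin{proof}
Put $s_k=s(x^k)$. By Lemma \ref{onestep}(ii),
\[
\EE s_{k+1}=\EE s_k+\EE\gamma(s_k),\qquad\EE s_{k+1}^2\ge\EE s_k^2+\tfrac12\EE\,\alpha(s_k)^2 .
\]
Since $0<s_k<s_*$, the series $\sum_k\EE\,\alpha(s_k)^2$ converges. So $\alpha(s_k)\to0$ almost surely, which means that $s_k\to s_*$ and $|x^k|\to1$. By bounded convergence, $\EE s_k\to s_*$ and $\EE|x^k|^{-2}\to1$.

As $t(x^0,y^0)=0$ and $s_0=\frac12$, Lemma \ref{onestep}(iii) gives
\[
\re\EE\big[\zeta\,t(x^k,y^k)\big]\ge\frac1{2e^2\delta^2}\sum_{j<k}\EE\gamma(s_j)=\frac{\EE s_k-\frac12}{2e^2\delta^2}.
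\]
Finally, $s_*-\frac12\ge\frac12(s_*+1)=\frac12\log(e/\delta)$, because $s_*\ge2$.
\end{proof}

\subsection{Transfer to the disk}

Call a map $X=(f,g)$ \emph{admissible} if it is holomorphic near $\overline\D$ with values in $Q$, $f$ is a pair of polynomials, $0<s(f)<s_*$ on $\overline\D$, and $s(f)>\frac14$ on $\T$. For such $X$ and a continuous $\Theta:S\to\C^2$ put
\begin{align*}
I(X,\Theta)&=\int_\T\Theta\big(\zeta,X(\zeta)\big)\,dm(\zeta),\\
\HP\Theta(\zeta,x,y)&=\int_\T\Theta(\zeta,x_w,y_w)\,dm(w).
\end{align*}
The function $\HP\Theta$ is again continuous on $S$. The following lemma is the disk-gluing construction of \cite{Po91,BS92}, adapted to $Q$.

\begin{lemma}\label{glue}
Let $X$ be admissible, $\Theta:S\to\C^2$ continuous, and $\varepsilon>0$. Then there is an admissible $\widetilde X$ with $|I(\widetilde X,\Theta)-I(X,\HP\Theta)|<\varepsilon$.
\end{lemma}

\begin{proof}
Let $\Gamma(\zeta,w)$ be the point $(x_w,y_w)$ obtained from $(\zeta,X(\zeta))$ by \eqref{step}. Then $\Gamma$ is continuous on $\T\times\C$, entire in $w$, and $\Gamma(\zeta,0)=X(\zeta)$. By Lemma \ref{onestep}, the sets
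\[
Z=X(\overline\D)\cup\Gamma(\T\times\overline\D),\qquad Z'=\big\{(\zeta,\Gamma(\zeta,w)):\ \zeta,w\in\T\big\}
\]
are compact subsets of $Q\cap\{0<s<s_*\}$ and of $S$ respectively.

Let $\eta>0$. Truncate the Taylor series of $\Gamma$ in $w$, and approximate its coefficients uniformly on $\T$ by Laurent polynomials. This gives a finite sum $R(z,w)=\sum_{j\ge1}c_j(z)w^j$, with $\C^4$-valued Laurent polynomials $c_j$, such that
\begin{equation}\label{approx}
\big|X(z)+R(z,w)-\Gamma(z/|z|,w)\big|<\eta
\end{equation}
for $|z|=1$ and $|w|\le1$. By compactness there is $r\in(0,1)$ such that \eqref{approx} holds for $r\le|z|\le1$ and $|w|\le1$. For all large $N$, the function $R(z,z^N)$ is a polynomial whose norm is less than $\eta$ on $|z|\le r$. For such $N$, the map
\[
Y_N(z)=X(z)+R(z,z^N)
\]
sends all of $\overline\D$ into the $\eta$-neighborhood of $Z$, and $|Y_N(\zeta)-\Gamma(\zeta,\zeta^N)|<\eta$ on $\T$.

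The map $\pi(x,y)=(x,y/(x\cdot y))$ is holomorphic near $Z$, takes values in $Q$, and is the identity on $Q$. So there is $C$, depending only on $Z$, such that for small $\eta$ the map $X_N=\pi\circ Y_N$ is holomorphic near $\overline\D$ and
\[
|X_N(\zeta)-\Gamma(\zeta,\zeta^N)|\le C\eta\quad\forall\ \zeta\in\T .
\]
Since $\pi$ does not change $x$, the first component of $X_N$ is a pair of polynomials. By compactness of $Z$ and $Z'$ we can fix $\eta$ so small that, for all large $N$, the map $X_N$ is admissible and
\[
\Big|I(X_N,\Theta)-\int_\T\Theta\big(\zeta,\Gamma(\zeta,\zeta^N)\big)\,dm(\zeta)\Big|<\frac\varepsilon2 .
\]
For continuous $F$ on $\T^2$ we have $\int_\T F(\zeta,\zeta^N)\,dm\to\int_{\T^2}F\,dm\,dm$, as one checks on monomials. So the last integral tends to $I(X,\HP\Theta)$, and we may take $\widetilde X=X_N$ with $N$ large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t3}]
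Adding zero components shows that $C_{\mu,n}\ge C_{\mu,2}$, so we only need pairs. The constant pair $f=(\delta,0)$ forces $g_1=1/\delta$, whence $C_{\mu,2}(\delta)\ge1/\delta$. If $e^{-2}<\delta\le1$, then $\delta\Lambda(\delta)\le3e^2<30$, and this pair gives the lower bounds in (i) and (ii). So in these two parts we assume $\delta\le e^{-2}$.

(i) Let $\Theta(\zeta,x,y)=\big(\zeta\,t(x,y),|x|^{-2}\big)$. The constant map $X^0=(x^0,y^0)$ is admissible, and
\[
I(X^0,\HP^k\Theta)=\EE\,\Theta(\zeta,x^k,y^k).
\]
Since $4e^2<30$, Lemma \ref{walk} lets us fix $k$ with
\[
\big|\EE[\zeta\,t(x^k,y^k)]\big|>\frac{\Lambda(\delta)}{30}\big(\EE|x^k|^{-2}\big)^{1/2}.
\]
Starting from $X^0$, apply Lemma \ref{glue} $k$ times, with the functions $\HP^{k-1}\Theta,\dots,\HP\Theta,\Theta$ in this order. We obtain an admissible $X=(f,g^0)$ for which $I(X,\Theta)$ is within $k\varepsilon$ of $\EE\,\Theta(\zeta,x^k,y^k)$. For small $\varepsilon$ this gives
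\[
\left|\int_\T\zeta\,t(f,g^0)\,dm\right|>\frac{\Lambda(\delta)}{30}\left(\int_\T\frac{dm}{|f|^2}\right)^{1/2}.
\]
By admissibility, $\delta<|f|<1$ on $\overline\D$. Lemma \ref{inv} now proves (i).

(ii) The upper bound is Theorem \ref{t1}. For the lower bound let $\xi\in\T\setminus\supp\mu$, and let $f$ be the pair just constructed, so that $\|f\|_\infty<1$. For $0<r<1$,
\[
D_\lambda(f\circ\tau_{r\xi})\le\|f'\|_\infty^2\,D_\lambda(\tau_{r\xi})=\|f'\|_\infty^2\,\frac{1-r^2}{|1-r\overline\xi\lambda|^2}.
\]
The right side tends to $0$ uniformly on $\supp\mu$ as $r\to1$. By Lemma \ref{mult}(ii), $f\circ\tau_{r\xi}$ satisfies \eqref{data} for $r$ close to $1$. If $g$ is a multiplier solution for $f\circ\tau_{r\xi}$, then $g\circ\tau_{r\xi}$ is a bounded solution for $f$. Hence by (i),
\[
\|g\|_{\MD}\ge\|g\|_\infty=\|g\circ\tau_{r\xi}\|_\infty\ge\Lambda(\delta)/30 .
\]

(iii) Here an example of a classical type suffices. Fix an integer $N\ge1/\varepsilon$. By Lemma \ref{mult}(ii) there is $c=c(\mu,N)>0$ such that
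\[
f=c\,\big(z^N,(r-z)^N\big)
\]
has $\|f\|_{\MD}\le1$ for all $0<r\le1$. We have $|f|\ge\delta$ with $\delta=c(r/2)^N$. Any solution satisfies $g_2=c^{-1}(r-z)^{-N}+O(z^N)$ near $0$, so the coefficient of $z^{N-1}$ in $g_2$ is at least $c^{-1}r^{1-2N}$. Thus
\[
\|g\|_{\MD}\ge\|g\|_\infty\ge c'(\mu,N)\,\delta^{-2+1/N}.
\]
This covers $0<\delta\le c2^{-N}$. For larger $\delta$ the bound $C_{\mu,2}(\delta)\ge1/\delta$ suffices.
\end{proof}

\end{document}
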